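\documentclass{elsarticle}
\usepackage{amssymb, amsmath, enumerate}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newproof{proof}{Proof}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Pp}{\mathcal{P}}

\begin{document}

\begin{frontmatter}

\title{A Vinogradov mean value theorem for the representations of an integer by a ternary quadratic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational ternary quadratic polynomial with positive definite quadratic part. We prove an analogue of Vinogradov's mean value theorem, in every degree and for every $n$, for the integer solutions of $f(x)=n$. The loss in the exponent tends to zero as the number of variables grows. In degree one this gives the bound $\lambda^{1/2-3/p+o(1/p)}$, as $p\to\infty$, for the $L^p$ norms of eigenfunctions on a rational flat three-dimensional torus. Bourgain conjectured the exponent $1/2-3/p$. The proof is a differencing argument built from Kneser neighbors, and it uses the recently obtained zero-free half-plane for Dirichlet $L$-functions.
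\end{abstract}

\begin{keyword}
ternary quadratic forms \sep Kneser neighbors \sep mean value theorems \sep discrete restriction

\MSC[2020] 11E20 \sep 11L07 \sep 11P21 \sep 42B05
\end{keyword}

\end{frontmatter}

\section{Introduction}

Given a quadratic polynomial $f$ and an integer $n$, one asks first whether $f(x)=n$ has an integer solution, and next how the solutions are distributed. The two questions are closely linked. Write
\[
f(x)=Q(x)+2B(\nu,x)+c,
\]
where $Q$ is a positive definite rational form with bilinear form $B$, and $\nu$ and $c$ are rational. The solutions of $f(x)=n$ correspond to vectors of a given length in a lattice coset. So deciding what a polynomial represents amounts to deciding how the representations by a form fall into congruence classes.

For example, let $T_x=x(x+1)/2$. Gauss showed that $T_x+T_y+T_z$ represents every natural number $n$. The representations are the odd points on the sphere of radius $\sqrt{8n+3}$, and by Siegel's theorem there are $n^{1/2+o(1)}$ of them.

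For general ternary polynomials the basic tool is the theorem of Duke and Schulze-Pillot \cite{D88,DSP90}. Outside an understood family of exceptional integers, a positive ternary form has $n^{1/2+o(1)}$ representations of $n$. They are evenly spread over the ellipsoid and over the cosets of any fixed conductor. This underlies the work on almost universal ternary polynomials by Kane and Sun \cite{KS10}, Chan and Oh \cite{CO09}, and Haensch \cite{H14,H15}; see also Kane and Kim \cite{KK}.

That theory reaches conductors only up to a limited power of $n$. It leaves open whether the representations have hidden structure on a larger scale. They might, for instance, crowd into a coset of very large conductor, or into a set defined by many polynomial congruences and inequalities modulo one. A standard way to measure all such structure at once is a mean value of Vinogradov's type.

Let $f$ be ternary, and let $r(n)$ be the number of solutions of $f(x)=n$ in $\Z^3$. Let $J_{s,d}(n)$ be the number of $2s$-tuples of solutions $x_1,\dots,x_s,y_1,\dots,y_s$ such that
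\begin{equation}\label{system}
\sum_{i=1}^s P(x_i)=\sum_{i=1}^s P(y_i)\quad\text{for every polynomial $P$ of degree at most $d$.}
\end{equation}
On an ellipsoid there are $2j+1$ independent equations of degree $j$, given by the spherical harmonics. The total degree of the system is therefore
\[
K=\sum_{j=1}^d j(2j+1)=\frac{d(d+1)(4d+5)}{6}.
\]
The left sides of (\ref{system}) jointly take $O(n^{K/2})$ values, so Cauchy's inequality gives
\begin{equation}\label{lower}
J_{s,d}(n)\gg r(n)^{2s}\,n^{-K/2}.
\end{equation}
Our main result, Theorem \ref{main}, states that for every $f$, every $d$ and every $n\geq1$,
\begin{equation}\label{upper}
J_{s,d}(n)\ll n^{\,s-K/2+\eta(s,d)},\qquad\text{where }\eta(s,d)\to0\text{ as }s\to\infty .
\end{equation}
By (\ref{lower}), the exponent $s-K/2$ cannot be lowered. This is the shape of Vinogradov's original theorem for an interval. The theorem also shows that a Weyl sum over the representations, with arbitrary bounded weights, saves a power of $n$ at all but $n^\varepsilon$ of its roughly $n^{K/2}$ frequencies.

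We know of no earlier bound of this shape in any degree. For $d=1$, the quantity $J_{s,1}$ is the additive energy of the lattice points on a sphere. Put $X=\sqrt n$, so that the expected size is $X^{2s-3}$ for $s\geq3$. The divisor bound gives $X^{2s-2+\varepsilon}$. Benatar and Maffucci \cite{BM19} and Mudgal \cite{M22} improved this by incidence geometry, and Mudgal's exponent tends to $2s-5/2$. The exponent in (\ref{upper}) tends to $2s-3$.

The case $d=1$ bears on Bourgain's discrete restriction conjecture \cite{B93}. On the three-dimensional torus, the conjecture says that an eigenfunction $\phi$ with eigenvalue $\lambda^2$ satisfies $\|\phi\|_p\ll\lambda^{1/2-3/p+\varepsilon}\|\phi\|_2$ for $p\geq6$. The analogous statement for large $p$ is known in every dimension from four on \cite{BD15}. The proofs rest on the circle method, which is not available for ternary forms. Corollary \ref{torus} gives the exponent $1/2-3/p+O(p^{-25/24})$. We do not reach the conjectured exponent for any fixed finite $p$, nor $\eta(s,d)=\varepsilon$ for any fixed $s$.

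Vinogradov's method depends on translations, and an ellipsoid has none. We use instead the rational rotations that come from Kneser's neighbors \cite{K57} at small split primes. These are the steps of Linnik's ergodic method \cite{L68,EMV}. Each rotation $\gamma$ acts on only a small part of the solutions, but together they let us replace a phase $P$ by $P-P'\circ\gamma$. Taking $P'=P$ moves the large frequencies into a proper subspace, and few are lost, because the kernel leads to a problem in one variable. Taking $P'$ independent of $P$ shows that a proper subspace holds only a small share of the large frequencies. Comparing the two statements proves the theorem.

Differencing along torus orbits was used by Venkatesh \cite{V10}. Bounding a set of large frequencies by forcing it to grow is an idea from \cite{BGK06,BFLM11}. As in the work of Blomer, Brumley and Radziwi\l\l\ \cite{BBR}, we need many small split primes. These come from the zero-free half-plane proved in the preprint \cite{OAI}, which is used only in Lemma \ref{primes}.

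\section{Preliminaries}

We use the language of quadratic spaces and lattices from \cite{OM}, and write $e(z)=e^{2\pi iz}$. The letter $\varepsilon$ denotes an arbitrarily small positive number, and $t$ a fixed positive number. Implied constants may depend on $f,d,s,t,\varepsilon$, and $n$ is assumed large in terms of these. Constants that occur in exponents depend only on $d$.

The system (\ref{system}) is unchanged by an invertible affine substitution, and an upper bound for a set of points also holds for its subsets. After completing the square and clearing denominators, it is thus enough to treat the vectors $x$ with $Q(x)=n$ in an integral lattice $L$ on a positive ternary space $V$.

Let $L_1=L,L_2,\dots,L_h$ be lattices on $V$ that represent the proper classes in the genus of $L$. Identify $L_1+\dots+L_h$ with $\Z^3$, and scale $Q$ so that $B$ is integral on $\Z^3$. Put
\[
X=\sqrt n,\qquad S=\{x\in L_1\cup\dots\cup L_h: Q(x)=n\}.
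\]
A prime $p>3$ is \emph{good} if all the lattices $(L_i)_p$ are equal and unimodular. All but finitely many primes are good.

We quote two theorems.
\begin{enumerate}[(A)]
\item No Dirichlet $L$-function has a zero with real part greater than $7/8$ \cite{OAI}. Any constant less than $1$ would serve our purpose.
\item Let $k=d(d+1)/2$. The system $\sum_{i\leq k}(w_i^j-z_i^j)=0$, $1\leq j\leq d$, has $O(T^{k+\varepsilon})$ integer solutions with $|w_i|,|z_i|\leq T$ \cite{BDG16,W19}. By Cauchy's inequality the same bound holds for any prescribed right sides.
\end{enumerate}

The first lemma is well known.

\begin{lemma}\label{plane}
Every affine plane contains $O(X^\varepsilon)$ points of $S$. In particular, $|S|\ll X^{1+\varepsilon}$.
\end{lemma}

\begin{proof}
We may assume that the plane contains three points of $S$. They are not collinear, so the integer points of the plane form a translate of a binary lattice with a basis of length $O(X)$. Completing squares turns the equation $Q(x)=n$ on this translate into $u^2+\Delta w^2=m$, where $\Delta$ and $m$ are positive integers and $m\ll X^{O(1)}$. An imaginary quadratic field has at most $6\tau(m)$ integers of norm $m$, where $\tau$ is the divisor function. This proves the first claim. The second follows because $S$ is covered by $O(X)$ planes.
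$\square$ \end{proof}

Let $\Pp$ be the set of good primes $p\in(X^{5t},2X^{5t}]$ for which $-n\,dL$ is a nonzero square modulo $p$. Here $dL$ is the discriminant of $L$. Put $D=|\Pp|$.

\begin{lemma}\label{primes}
We have $D\gg X^{5t}/\log X$.
\end{lemma}

\begin{proof}
Let $\chi$ be the character of the imaginary quadratic field $\Q(\sqrt{-n\,dL})$. Its conductor is $O(n)$. By (A) and the explicit formula \cite[\S\S19--20]{Dav},
\[
\sum_{p\leq T}\chi(p)\log p\ll T^{7/8}\log^2(nT).
\]
Only $O(\log n)$ primes divide $n$ or fail to be good. The lemma now follows from the prime number theorem.
$\square$ \end{proof}

Recall that a $p$-neighbor of $L_i$ is a lattice in the same genus that meets $L_i$ in a sublattice of index $p$. For good $p$, the $p$-neighbors correspond to the $p+1$ isotropic lines $\ell$ of $L_i/pL_i$. A vector of $L_i$ lies in the neighbor attached to $\ell$ exactly when it is orthogonal to $\ell$ modulo $p$ \cite{K57}.

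For $p\in\Pp$, let $\Gamma_p$ be the set of $g\in O^+(V)$ that carry a $p$-neighbor of some $L_i$ onto some $L_j$. Let $\Gamma$ be the union of the $\Gamma_p$.

\begin{lemma}\label{neighbors}
Let $p,p'\in\Pp$.
\begin{enumerate}[(1)]
\item We have $|\Gamma_p|\ll p$. For $g\in\Gamma_p$, the entries of $g$ and $g^{-1}$ are bounded, and their denominators divide $c_0p$ for a fixed integer $c_0$.
\item For each $x\in S$ there is $g\in\Gamma_p$ with $gx\in S$. For each $y\in S$ there are $O(1)$ elements $g\in\Gamma_p$ with $g^{-1}y\in S$.
\item If $g\in\Gamma_p$, $g'\in\Gamma_{p'}$ and $p\neq p'$, then the order of $g'^{-1}g$ is $2$ or infinite. In particular, the sets $\Gamma_p$ are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each $L_i$ has $p+1$ neighbors and finitely many isometries. If $g$ carries a neighbor of $L_i$ onto $L_j$, then $pgL_i\subseteq L_j$ and $pg^{-1}L_j\subseteq L_i$. The entries are bounded because $O^+(V_\R)$ is compact.

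(2) Let $x\in S\cap L_i$. The orthogonal complement of $x$ in $L_i/pL_i$ has discriminant $n\,dL$, so it is a hyperbolic plane. Hence $x$ lies in exactly two $p$-neighbors of $L_i$, and each is properly isometric to some $L_j$. This proves the first claim.

Now suppose that $g$ carries a neighbor of $L_i$ onto $L_j$, and that $g^{-1}y\in S$. Then $gL_i$ is a neighbor of $L_j$ whose localization at $p$ contains $y$. By the same argument there are at most two such neighbors. So there are $O(1)$ choices for $g$.

(3) In a hyperbolic basis, $L_p$ is carried to a given neighbor by the rotation with eigenvalues $p,1,p^{-1}$, whose spinor norm is $p$. At a good prime, the rotations of the local lattice have unit spinor norms. Thus the spinor norm of $g\in\Gamma_p$ has odd order at $p$ and even order at every other good prime. So the spinor norm of $\gamma=g'^{-1}g$ has odd order at $p$.

A rotation of $V$ of finite order has order $1,2,3,4$ or $6$. When the order is not $2$, its spinor norm is the square class of $1+\operatorname{tr}\gamma\in\{1,2,3,4\}$. Since $p>3$, this is impossible.
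$\square$ \end{proof}

For $y\in S$, put $\Gamma(y)=\{g\in\Gamma:g^{-1}y\in S\}$, so that $|\Gamma(y)|\ll D$. Call $y$ \emph{regular} if the vectors $g^{-1}y$, for $g\in\Gamma$, are distinct. A nontrivial rotation fixes at most two points of $S$, and $|\Gamma|\ll DX^{5t}\ll X^{10t}$. Hence all but $O(X^{20t})$ points of $S$ are regular.

\begin{lemma}\label{cosets}
Let $y$ be regular.
\begin{enumerate}[(1)]
\item For every proper closed subgroup $H$ of $O^+(V_\R)$, each coset $g_0H$ contains $O(X^\varepsilon)$ elements of $\Gamma(y)$, uniformly in $H$ and $g_0$.
\item There are $O(D^{3/2}X^\varepsilon)$ pairs $g,g'\in\Gamma(y)$ for which $g'^{-1}g$ has order $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The points $g^{-1}y$, for $g\in\Gamma(y)\cap g_0H$, are distinct points of $S$ in a single $H$-orbit. By the classification of the closed subgroups of $SO(3)$, either $|H|\leq60$ or $H$ preserves a line. In the second case each orbit lies in two parallel planes, and Lemma \ref{plane} applies.

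(2) Lift each rotation to a unit quaternion. Then $g'^{-1}g$ has order $2$ exactly when the two lifts are orthogonal in $\R^4$. Join such pairs by an edge to form a graph on $\Gamma(y)$.

The unit quaternions orthogonal to the lifts of two distinct rotations form a great circle. This circle maps onto a coset of a circle subgroup. By (1), two distinct vertices therefore have $O(X^\varepsilon)$ common neighbors in the graph. The sum of the squares of the degrees is then $O(D^2X^\varepsilon)$, and Cauchy's inequality bounds the number of edges.
$\square$ \end{proof}

The next lemma takes the place of van der Corput's inequality.

\begin{lemma}\label{difference}
Let $t\leq1/100$, and let $H_1,\dots,H_d$ be proper closed subgroups of $O^+(V_\R)$. Let $(F_\xi)_{\xi\in\Xi}$ be a nonempty finite family of functions on $S$ with
\[
|F_\xi|\leq1,\qquad \Big|\sum_{x\in S}F_\xi(x)\Big|\geq X^{1-t}.
\]
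Let $I$ be either $\Xi\times\Xi$ or its diagonal. Then there are a rotation $\gamma\in\Gamma^{-1}\Gamma$ of infinite order, lying in no $H_j$, and a set $S'\subseteq S\cap\gamma^{-1}S$, such that
\[
\Big|\sum_{x\in S'}F_\xi(x)\overline{F_{\xi'}(\gamma x)}\Big|\geq X^{1-13t}
\]
for at least $X^{-13t}|I|$ pairs $(\xi,\xi')\in I$.
\end{lemma}

\begin{proof}
After multiplying each $F_\xi$ by a constant of modulus one, we may assume that its sum is positive. For each $x\in S$ and $p\in\Pp$, choose $g_{x,p}\in\Gamma_p$ with $g_{x,p}x\in S$. For $y\in S$ put
\[
\Gamma_0(y)=\{g_{x,p}: g_{x,p}x=y\}\subseteq\Gamma(y),\qquad
T_\xi(y)=\sum_{g\in\Gamma_0(y)}F_\xi(g^{-1}y).
\]
The pair $(y,g)$ determines $(x,p)$, so $\sum_yT_\xi(y)=D\sum_xF_\xi(x)$. The points that are not regular contribute $O(DX^{20t})$. Writing $\sum'$ for a sum over regular points, we get
\[
\operatorname{Re}\sum\nolimits'_yT_\xi(y)\geq\tfrac12DX^{1-t}.
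\]
Apply Cauchy's inequality to each $T_\xi$ if $I$ is the diagonal, and to the average of the $T_\xi$ otherwise. In both cases Lemma \ref{plane} gives
\begin{equation}\label{cauchy}
\frac1{|I|}\sum_{(\xi,\xi')\in I}\ \sum\nolimits'_y\ \sum_{g,g'\in\Gamma_0(y)}F_\xi(g^{-1}y)\overline{F_{\xi'}(g'^{-1}y)}\gg D^2X^{1-2t-\varepsilon}.
\end{equation}

Discard the pairs $(g,g')$ for which $g'^{-1}g$ has finite order or lies in some $H_j$. For a regular $y$, there are $O(D)$ pairs that belong to the same prime, by Lemma \ref{neighbors}(2). By Lemma \ref{neighbors}(3) and Lemma \ref{cosets}, there are $O(D^{3/2}X^\varepsilon)$ other discarded pairs. The discarded terms thus contribute $O(D^{3/2}X^{1+2\varepsilon})$ to (\ref{cauchy}). This is negligible, because $D^{1/2}\gg X^{5t/2-\varepsilon}$ by Lemma \ref{primes}.

There are $O(D^2X^{10t})$ pairs in $\Gamma\times\Gamma$. So one remaining pair $(g,g')$ contributes $\gg X^{1-12t-\varepsilon}$ in absolute value. Put $\gamma=g'^{-1}g$, and let $S'$ be the set of points $g^{-1}y$ with $y$ regular and $g,g'\in\Gamma_0(y)$. Then
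\[
\frac1{|I|}\sum_{(\xi,\xi')\in I}\Big|\sum_{x\in S'}F_\xi(x)\overline{F_{\xi'}(\gamma x)}\Big|\gg X^{1-12t-\varepsilon}.
\]
Each inner sum is $O(X^{1+\varepsilon})$, and the lemma follows.
$\square$ \end{proof}

We now introduce the frequencies. Let $\Hh_j$ be the space of rational forms of degree $j$ on $V$ that are harmonic for $Q$. We use the following classical facts.
\begin{itemize}
\item The space $\Hh_j$ has dimension $2j+1$, and $O^+(V_\R)$ acts irreducibly on $\Hh_j\otimes\R$.
\item Every form of degree $j$ is uniquely the sum of an element of $\Hh_j$ and a multiple of $Q$.
\item A rotation through the angle $\theta$ acts on $\Hh_j$ with eigenvalues $e^{im\theta}$, $|m|\leq j$.
\end{itemize}

Fix a basis $h_{j,1},\dots,h_{j,2j+1}$ of $\Hh_j$ with integer coefficients. Choose primes $N_j\in(X^j,2X^j]$, and put
\[
\G=\bigoplus_{j=1}^d\F_{N_j}^{\,2j+1},\qquad
P_\xi(x)=\sum_{j,i}\frac{\xi_{j,i}\,h_{j,i}(x)}{N_j}\in\R/\Z\quad(\xi\in\G,\ x\in\Z^3).
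\]
Note that $|\G|\asymp X^K$.

For $\gamma\in\Gamma^{-1}\Gamma$, the map $h\mapsto h\circ\gamma$ on $\Hh_j$ and its inverse have matrices whose numerators and denominators are $X^{O(t)}$. From now on, $t_0$ denotes a small positive constant that depends only on $d$. For $t\leq t_0$ these matrices can be reduced modulo $N_j$. They define an automorphism $\gamma^*$ of $\G$ with
\[
P_\xi(\gamma x)=P_{\gamma^*\xi}(x)\qquad\text{whenever }x,\gamma x\in\Z^3 .
\]
All integer matrices that occur below have at most $2d+1$ columns and entries of size $X^{O(t)}$. For $t\leq t_0$ their minors are smaller than $N_j$. They therefore have the same rank modulo $N_j$ as over $\Q$.

For a subgroup $W$ of $\G$ and any $t>0$, define
\[
R(W,t)=\max_{a}\ \#\Big\{\xi\in W:\ \Big|\sum_{x\in S}a(x)e(P_\xi(x))\Big|\geq X^{1-t}\Big\},
\]
where $a$ runs over all functions on $S$ with $|a|\leq1$. We call the frequencies counted here \emph{$t$-large} for $a$. We may multiply $a$ by any $e(P_{\xi_0})$. So every coset of $W$ also contains at most $R(W,t)$ frequencies that are $t$-large for a given $a$.

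Two subgroups are attached to a nonzero vector $v\in\Z^3$. The first is
\[
W_v=\Big\{\xi\in\G:\ \sum_i\xi_{j,i}h_{j,i}(v)\equiv0\bmod N_j\ \text{ for all }j\Big\}.
\]
For the second, consider the zonal harmonics
\[
z_j(x)=\sum_{0\leq m\leq j/2}c_{j,m}B(x,v)^{j-2m}\big(Q(x)Q(v)\big)^m\in\Hh_j .
\]
Here the $c_{j,m}$ are the coefficients of the $j$th Legendre polynomial, multiplied by a fixed integer so that $z_j$ always has integer coordinates in our basis. We have $c_{j,0}\neq0$ and $z_j(v)\neq0$. Put $Z_v=\bigoplus_j\F_{N_j}z_j\subseteq\G$.

\begin{lemma}\label{zonal}
If $0<|v|\leq X^{u}$, then $R(Z_v,t)\ll X^{d(d+1)(t+u)+\varepsilon}$.
\end{lemma}

\begin{proof}
Let $k=d(d+1)/2$ and $|a|\leq1$. By orthogonality,
\[
\sum_{\lambda_j\bmod N_j}\Big|\sum_{x\in S}a(x)e\Big(\sum_j\frac{\lambda_jz_j(x)}{N_j}\Big)\Big|^{2k}\leq N_1\cdots N_d\,M,
\]
where $M$ is the number of solutions in $S^{2k}$ of
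\[
\sum_{i\leq k}\big(z_j(x_i)-z_j(y_i)\big)\equiv0\bmod N_j\qquad(1\leq j\leq d).
\]
The left side of the $j$th congruence is $O(X^{j(1+u)})$. So there are $O(X^{ku})$ possibilities for the integer values of all the left sides.

On $S$, the function $z_j$ is a polynomial of exact degree $j$ in the integer $B(x,v)\ll X^{1+u}$. Each possibility therefore determines the numbers $\sum_i\big(B(x_i,v)^j-B(y_i,v)^j\big)$ for $j\leq d$. By (B), there are $O(X^{k(1+u)+\varepsilon})$ choices for the integers $B(x_i,v)$ and $B(y_i,v)$. By Lemma \ref{plane}, each choice comes from $O(X^\varepsilon)$ tuples.

Hence $M\ll X^{k+2ku+\varepsilon}$, and the moment is $O(X^{2k+2ku+\varepsilon})$. Each $t$-large frequency contributes at least $X^{2k(1-t)}$ to it.
$\square$ \end{proof}

\begin{lemma}\label{proper}
If $t\leq t_0$ and $0<|v|\leq X^{2t}$, then
\[
R(W_v,t)\leq\big(X^{13t}R(\G,13t)\big)^{1-4^{-d}}.
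\]
\end{lemma}

\begin{proof}
We may assume that $|S|\geq X^{1-t}$, since otherwise the left side is zero. Then $R(W,t)\geq1$ for every subgroup $W$. Put $\rho=X^{13t}R(\G,13t)$. We construct subgroups
\[
W_v=W^{(0)}\supseteq W^{(1)}\supseteq\dots\supseteq W^{(2d)}
\]
such that
\begin{equation}\label{square}
R(W^{(m)},t)^2\leq\rho\,R(W^{(m+1)},t).
\end{equation}
The $j$th component of $W^{(m)}$ will be the kernel modulo $N_j$ of a nonzero integer matrix $A_j^{(m)}$ with entries $X^{O(t)}$. For $m=0$ this is the row $(h_{j,i}(v))_i$, which is nonzero because $z_j(v)\neq0$.

Suppose that $W=W^{(m)}$ has been constructed. The real kernel $U_j$ of $A_j^{(m)}$ is a proper subspace of $\Hh_j\otimes\R$. If $U_j\neq0$, let $H_j$ be its stabilizer, which is a proper closed subgroup by irreducibility. If $U_j=0$, let $H_j$ be trivial.

Choose $a$ attaining $R(W,t)$, and let $\Xi\subseteq W$ be its set of $t$-large frequencies in $W$. Apply Lemma \ref{difference} with $F_\xi=a\,e(P_\xi)$ and $I=\Xi\times\Xi$. With the resulting $\gamma$ and $S'$, define
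\begin{equation}\label{weight}
b(x)=a(x)\overline{a(\gamma x)}\ \text{ for }x\in S',\qquad b(x)=0\ \text{ otherwise.}
\end{equation}
Then $\xi-\gamma^*\xi'$ is $13t$-large for $b$, for at least $X^{-13t}|\Xi|^2$ pairs $(\xi,\xi')$.

Put $W^{(m+1)}=W\cap\gamma^*W$. Once the value of $\xi-\gamma^*\xi'$ is given, $\xi$ lies in a single coset of $W^{(m+1)}$, and $\xi$ determines $\xi'$. Since $\xi$ is $t$-large for $a$, each value comes from at most $R(W^{(m+1)},t)$ pairs. This proves (\ref{square}).

The matrix $A_j^{(m+1)}$ is obtained by stacking $A_j^{(m)}$ on $A_j^{(m)}(\gamma^*)^{-1}$ and clearing denominators. Its entries are again $X^{O(t)}$. Since $\gamma\notin H_j$, each nonzero $U_j$ loses dimension at this step. The initial dimensions are $2j\leq2d$, and the dimensions modulo $N_j$ agree with the real ones. Hence $W^{(2d)}=0$ and $R(W^{(2d)},t)=1$. Iterating (\ref{square}) gives $R(W_v,t)\leq\rho^{1-2^{-2d}}$.
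$\square$ \end{proof}

\section{Main Result}

Put $\beta=4^{-d}/6$.

\begin{theorem}\label{main}
For every $d\geq1$ there is a constant $C=C(d)$ with the following properties.
\begin{enumerate}[(1)]
\item For every $t>0$,
\[
R(\G,t)\ll X^{Ct^\beta}.
\]
\item For every rational ternary quadratic polynomial $f$ with positive definite quadratic part, every $s\geq1$ and every $n\geq1$,
\[
J_{s,d}(n)\ll_{f,s,d} n^{\,s-K/2+Cs^{-\beta}},\qquad K=\frac{d(d+1)(4d+5)}6 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For part (1), first let $t\leq t_1:=t_0/13$. Choose $a$ attaining $R(\G,t)$, and let $\Xi$ be its set of $t$-large frequencies. We may assume that $\Xi$ is not empty. Apply Lemma \ref{difference} with $F_\xi=a\,e(P_\xi)$, with $I$ the diagonal, and with all $H_j$ trivial. We obtain a rotation $\gamma$ of infinite order and a weight $b$ as in (\ref{weight}). For at least $X^{-13t}|\Xi|$ elements $\xi\in\Xi$, the frequency $(1-\gamma^*)\xi$ is $13t$-large for $b$.

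By Lemma \ref{neighbors}(1), a multiple of $\gamma-1$ is an integer matrix of rank two with entries $O(X^{10t})$. So the axis of $\gamma$ contains a nonzero $v\in\Z^3$ with $|v|\leq X^{21t}$. Since $\gamma v=v$, the image of $1-\gamma^*$ lies in $W_v$.

Since $\gamma$ has infinite order, its fixed space in $\Hh_j$ is the line spanned by $z_j$. The same is true modulo $N_j$, because the rank is preserved and the coordinates of $z_j$ are smaller than $N_j$. Hence the kernel of $1-\gamma^*$ is $Z_v$. Each fiber of $1-\gamma^*$ thus contains at most $R(Z_v,t)$ elements of $\Xi$, and
\[
X^{-13t}R(\G,t)\leq R(Z_v,t)\,R(W_v,13t).
\]
Now apply Lemma \ref{zonal} with $u=21t$, and Lemma \ref{proper} with $13t$ in place of $t$. For some $C_1=C_1(d)$, this gives
\begin{equation}\label{recursion}
R(\G,t)\ll X^{C_1t}\,R(\G,169t)^{1-4^{-d}}\qquad(t\leq t_1).
\end{equation}

Put
\[
\varphi(t)=\limsup_{n\to\infty}\frac{\log\max(1,R(\G,t))}{\log X}.
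\]
Then $\varphi(t)\leq K$ for all $t$, and by (\ref{recursion}),
\[
\varphi(t)\leq C_1t+(1-4^{-d})\varphi(169t)\qquad(t\leq t_1).
\]
Since $\log169<6$, the number $\kappa=169^\beta(1-4^{-d})$ is less than $1$. Choose $C_2$ with $C_2\geq Kt_1^{-\beta}$ and $C_2(1-\kappa)\geq C_1$.

The inequality $\varphi(t)\leq C_2t^\beta$ holds for $t\geq t_1$. If $t<t_1$ and it holds at $169t$, then
\[
\varphi(t)\leq C_1t+\kappa C_2t^\beta\leq C_2t^\beta .
\]
By induction it holds for all $t>0$. This proves (1) with the constant $C_2+1$.

For part (2), we make the reduction from the start of Section 2, and count solutions of (\ref{system}) with all variables in $S$. Each solution satisfies the equation for $h_{j,i}$ modulo $N_j$. By orthogonality, the number of solutions is at most
\[
\frac1{|\G|}\sum_{\xi\in\G}\Big|\sum_{x\in S}e(P_\xi(x))\Big|^{2s}.
\]
Take $t=K/(2s)$. The frequencies that are not $t$-large contribute at most $X^{2s(1-t)}=X^{2s-K}$. By part (1) and Lemma \ref{plane}, the others contribute at most
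\[
\frac{R(\G,t)\,|S|^{2s}}{|\G|}\ll X^{2s-K+(C_2+1)t^\beta+\varepsilon}.
\]
This proves (2), after enlarging $C$.
$\square$ \end{proof}

We end with three consequences. The first concerns eigenfunctions.

\begin{corollary}\label{torus}
There is an absolute constant $C$ with the following property. On a rational flat three-dimensional torus, every Laplace eigenfunction $\phi$ with eigenvalue $\lambda^2\geq1$ satisfies
\[
\|\phi\|_p\ll\lambda^{\frac12-\frac3p+Cp^{-25/24}}\|\phi\|_2\qquad(4\leq p<\infty).
\]
The implied constant depends only on $p$ and the torus.
\end{corollary}

\begin{proof}
Identify the torus with $\R^3/\Z^3$. The projection onto the eigenspace is convolution with $E(\theta)=\sum_{Q(x)=n}e(x\cdot\theta)$, for an integral form $Q$ and an integer $n\asymp\lambda^2$. Let $s=\lfloor p/4\rfloor$ and $\|\phi\|_2=1$.

By Young's inequality, the projection has norm at most $\|E\|_{2s}$ from the dual of $L^{4s}$ to $L^{4s}$. This norm is the square of its norm from $L^2$ to $L^{4s}$. Hence
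\[
\|\phi\|_{4s}^{4s}\leq\|E\|_{2s}^{2s}=J_{s,1}(n)\ll\lambda^{2s-3+O(s^{-1/24})}.
\]
By Lemma \ref{plane}, $\|\phi\|_\infty\ll\lambda^{1/2+\varepsilon}$. Now use $\|\phi\|_p^p\leq\|\phi\|_\infty^{p-4s}\|\phi\|_{4s}^{4s}$.
$\square$ \end{proof}

The second says that sums from any large set of representations take almost as many values as their size allows.

\begin{corollary}\label{sumset}
For every $d\geq1$ and $\varepsilon>0$ there are $s\geq1$ and $\delta>0$ with the following property. If $A$ is any set of at least $n^{1/2-\delta}$ solutions of $f(x)=n$, then the vector of power sums
\[
(x_1^\alpha+\dots+x_s^\alpha)_{1\leq|\alpha|\leq d},\qquad x_1,\dots,x_s\in A,
\]
takes $\gg n^{K/2-\varepsilon}$ distinct values. In particular, taking $d=1$, the sumset $A+\dots+A$ has $\gg n^{3/2-\varepsilon}$ elements.
\end{corollary}

\begin{proof}
By Cauchy's inequality, the number of values is at least $|A|^{2s}/J_{s,d}(n)$. Choose $s$ with $Cs^{-\beta}\leq\varepsilon/2$, and take $\delta=\varepsilon/(4s)$.
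$\square$ \end{proof}

The third returns to congruence conditions. When $d\geq3$, the moduli may be far larger than the number of representations.

\begin{corollary}\label{conductor}
Let $P$ be a ternary integer polynomial of degree $d\geq1$ whose leading form is not divisible by $Q$. For every $\varepsilon>0$ there is $\delta>0$ such that, for every $n\geq1$,
\[
\Big|\sum_{f(x)=n}e\Big(\frac{aP(x)}q\Big)\Big|\leq n^{1/2-\delta}
\]
for all but $O_{f,P,\varepsilon}(n^\varepsilon)$ of the reduced fractions $a/q\in[0,1)$ with $q\leq n^{d/4}$.
\end{corollary}

\begin{proof}
On the ellipsoid $f(x)=n$, the polynomial $P$ is a constant plus a linear combination of the $h_{j,i}(x+\nu)$. By hypothesis, some $h_{d,i}$ has a nonzero coefficient.

Consider the solutions of the single equation $\sum_{m\leq s}(P(x_m)-P(y_m))=0$ in representations of $n$. The corresponding sums for all the other harmonics can be prescribed in $O(n^{(K-d)/2})$ ways, and the sum for this $h_{d,i}$ is then determined. By Cauchy's inequality, each prescription has at most $J_{s,d}(n)$ solutions.

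Apply the large sieve \cite[\S27]{Dav} to the $s$th power of the exponential sum, which has length $O(n^{d/2})$. We obtain
\[
\sum_{q\leq n^{d/4}}\ \sum_{\substack{a\bmod q\\(a,q)=1}}\Big|\sum_{f(x)=n}e\Big(\frac{aP(x)}q\Big)\Big|^{2s}\ll n^{K/2}J_{s,d}(n)\ll n^{s+Cs^{-\beta}}.
\]
The number of exceptional fractions is therefore $O(n^{2s\delta+Cs^{-\beta}})$. Choose $s$ and $\delta$ as in Corollary \ref{sumset}.
$\square$ \end{proof}

\end{document}
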